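# Burst energy and atom loss in the collapse of a shell-shaped Bose-Einstein condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We follow rigorously the implosion and explosion of a trapped condensate with scattering length $a<0$ and small three-body rate constant $L_3$, for an open set of spherically symmetric shell-shaped states. We prove that the collapse emits of order $L_3^{1/2}/a^2$ atoms with energies of order $a^2/L_3$. Almost all other atoms recombine, within a time proportional to $L_3^{3/5}$.

---

A large Bose-Einstein condensate with attractive interactions collapses. In the JILA experiment [1] many atoms were lost in the process, and a burst of hot atoms emerged from the trap center. Single collapse events have since been isolated in a box trap [2].

Without losses, the Gross-Pitaevskii (GP) equation has several collapse scenarios in three dimensions. In a weak collapse a vanishing number of atoms reaches the singularity [3]. In another scenario a thin spherical shell with a soliton profile falls to the center [4]. Merle, Raphaël and Szeftel [5] and Holmer, Perelman and Roudenko [6] constructed particular loss-free solutions of this kind, integrating backwards from the singularity.

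Kagan *et al.* [7] added three-body recombination to the GP equation. Saito and Ueda [8] found, by simulation and a scaling argument, that the burst energy is proportional to $a^2/L_3$. Santos and Shlyapnikov [9] confirmed this numerically for the JILA trap and computed the decay time and the burst and remnant fractions. Morris *et al.* [10] obtained numerically a loss proportional to $L_3^{1/2}$ in a single weak collapse. For a related model, Ruffenach [11] found numerically that a diverging number of weak collapses can give a finite loss at vanishing dissipation. On the rigorous side, Antonelli and Sparber [12] proved global existence and an upper bound on the energy. To our knowledge, it has not been proved for any initial state that a burst of energy $a^2/L_3$ occurs.

Here we prove this law, with upper and lower bounds, for an open set of shell states that do not depend on $L_3$. We also determine the size of the burst and the loss rate throughout the implosion.

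We take the equation of Ref. [9] in a spherical trap,
$$i\hbar\psi_t=\Big(-\frac{\hbar^2\nabla^2}{2m}+\frac{m\omega^2r^2}{2}+\frac{4\pi\hbar^2a}{m}|\psi|^2-\frac{i\hbar L_3}{12}|\psi|^4\Big)\psi .$$
With $u=(4\pi|a|)^{1/2}\psi$ and the time variable $\hbar t/2m$, it becomes
$$iu_t=Hu-2|u|^2u-i\varepsilon|u|^4u,\qquad H=-\nabla^2+\tfrac14\Omega^2r^2,\tag{1}$$
where $\Omega=2m\omega/\hbar$ and $\varepsilon=mL_3/(96\pi^2\hbar a^2)$. For $N$ atoms, $M:=\|u\|_2^2/4\pi=|a|N$. If $u_0,\nabla u_0,ru_0\in L^2$, Eq. (1) has a unique global solution in this class, with locally finite Strichartz norms [12].

A shell has parameters $p=(\theta,R,k,\eta)$: its phase, radius, inward wave number and inverse width. Put
$$y=\eta(r-R),\quad \phi=\theta-k(r-R),\quad b=\frac1{\eta R},\quad \tilde b=\frac{kb}{\eta},\quad \mu=2R^2\eta,$$
and $S=\operatorname{sech}y$, $\Theta=\tanh y$. Let $\zeta$ be a fixed smooth function of $r/R$, equal to $0$ for $r\le R/4$ and to $1$ for $r\ge R/2$. The shell state is
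$$u_p=\frac{R\eta}{r}\,e^{i\phi}\zeta\,\Big[S+\frac b3(yS-y^2S')-i\tilde b\,y^2S\Big].\tag{2}$$

Our result is the following. There is an absolute constant $\delta>0$ with this property. Suppose that $p_0$ and the spherically symmetric state $u_0$ satisfy $ru_0\in L^2$, $k_0>0$ and
$$b_0\le\delta^9,\quad 1\le\frac{\eta_0^2}{k_0^2}\le\frac72,\quad \Omega R_0^2\le1,\quad \eta_0\|u_0-u_{p_0}\|_2^2+\frac{\|\nabla(u_0-u_{p_0})\|_2^2}{\eta_0}\le b_0 .\tag{3}$$
Then for all sufficiently small $\varepsilon>0$ there is a collapse time $t_c\asymp R_0/\eta_0$ such that, for $0\le t\le t_c$,
$$-\frac{dM}{dt}\asymp\frac{\mu_0}{\tau}\min(\sigma^{-8/3},\sigma^{1/4}),\qquad \tau=\varepsilon^{3/5}\mu_0^{4/5},\quad\sigma=\frac{t_c-t+\varepsilon}{\tau}.\tag{4}$$
For $t_c\le t\le R_0^2$,
$$M(t)\le Cb_0M(0),\tag{5}$$
$$\langle u,Hu\rangle\asymp\varepsilon^{-1/2},\qquad \|\Pi u\|_2^2\asymp\varepsilon^{1/2}.\tag{6}$$
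Here $\Pi$ is the spectral projector of $H$ on the energies between $1/(C\varepsilon)$ and $C/\varepsilon$. The sign $\asymp$ denotes upper and lower bounds, and all constants in (4)–(6) are absolute. Equation (6) says that the burst has
$$E_{burst}\asymp\frac{\hbar^3a^2}{m^2L_3}\ \text{ per atom},\qquad N_{burst}\asymp\frac{(mL_3/\hbar)^{1/2}}{a^2},$$
whatever the initial atom number and the trap frequency, subject to (3).

The proof has three steps. We separate the shell from the radiation, control both until the shell has shrunk to the radius $\varepsilon^{1/2}$, and then show that its remains explode. Constants in $\lesssim$ and $O(\cdot)$ are independent of $\delta$. Those in $\asymp$ and $C_\delta$ may depend on it.

We remove the trap by the lens transformation [13],
$$u=\lambda^{3/2}e^{-i\Omega r^2\tan(\Omega t)/4}\,\tilde u(\tilde t,\lambda r),\qquad \lambda=1/\cos\Omega t,\quad \tilde t=\tan(\Omega t)/\Omega .$$
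For $t\le R_0^2$ we have $1\le\lambda\le2$ and $\tilde t\le 2R_0^2$. From now on $t$ stands for $\tilde t$. Then
$$i\tilde u_t=-\nabla^2\tilde u-2\lambda|\tilde u|^2\tilde u-i\varepsilon\lambda^4|\tilde u|^4\tilde u,\tag{7}$$
and $v=\lambda^{1/2}r\tilde u$ obeys
$$v_t=iv_{rr}+i\mathcal N(v)+\kappa v,\qquad \mathcal N(v)=\frac{2|v|^2v}{r^2}+i\varepsilon\lambda^2\frac{|v|^4v}{r^4},\tag{8}$$
with $0\le\kappa=\dot\lambda/2\lambda\le\Omega$. Define
$$\gamma=\varepsilon\lambda^2\eta^2,\qquad Y=\eta^2/k^2,\qquad\Gamma=8\gamma/(15\tilde b).$$
We work in the range
$$b\le\delta^8,\qquad \tfrac14\le Y\le4,\qquad\Gamma\le\tfrac74,\tag{9}$$
where $\tilde b,\gamma\lesssim b$. Unless stated otherwise, we scale lengths so that $\eta$ is of order one. We call a function local if it belongs to the space $\mathcal L$ with norm $\|\langle y\rangle F\|_{H^1}$, where $\langle y\rangle=(1+y^2)^{1/2}$.

We first build an approximate solution by the expansion used in [5,6], now including the loss. Substituting $v=R\eta e^{i\phi}q(t,y)$ in (8) gives
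$$\frac{i(q_t-\kappa q)}{\eta^2}+q_{yy}-(1+e_1)q-ie_2q_y+\frac{\dot k\,yq}{\eta^3}+i(be_2-2\tilde b)q+\frac{i\dot\eta}{\eta^3}(q+yq_y)+\frac{2|q|^2q}{(1+by)^2}+\frac{i\gamma|q|^4q}{(1+by)^4}=0 .$$
The deviations $e=(e_1,\dots,e_4)$ are defined by
$$\begin{aligned}\dot\theta+k\dot R+k^2&=\eta^2(1+e_1),&\dot R&=-2k+\eta e_2,\\ \dot k/\eta^3&=\tfrac43b+P_3+e_3,&\dot\eta/\eta^3&=4\tilde b-\tfrac{16}{15}\gamma+P_4+e_4,\end{aligned}\tag{10}$$
where $P_3,P_4$ are quadratic forms in $(b,\tilde b,\gamma)$ to be chosen. At $e=0$ and fixed $\lambda$, the operator $\eta^{-2}\partial_t$ maps these three parameters to polynomials in them with no terms below second order.

Let $Q=S+Q_1+Q_2$, with $Q_j$ of degree $j$ in $(b,\tilde b,\gamma)$. Put $L_0=1-\partial_y^2$, $L_+=L_0-6S^2$ and $L_-=L_0-2S^2$. The kernels of $L_+$ and $L_-$ are spanned by $S'$ and $S$. At first order we need
$$L_+\operatorname{Re}Q_1=b\big(\tfrac43yS-4yS^3\big),\qquad L_-\operatorname{Im}Q_1=\tilde b(2S+4yS')+\gamma\big(S^5-\tfrac{16}{15}(S+yS')\big).$$
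The terms in $b$ and $\tilde b$ give the corrections in (2). The term in $\gamma$ is solvable because $\int S^6=16/15$ and $\int S(S+yS')=1$. At second order, $P_3$ and $P_4$ enter through $P_3yS+iP_4(S+yS')$. Since also $\int ySS'=-1$, they can be chosen to meet both solvability conditions. All profiles and their derivatives are $O(\langle y\rangle^Ce^{-|y|})$. Hence $U=R\eta e^{i\phi}\zeta Q$ satisfies
$$iU_{rr}+i\mathcal N(U)+\kappa U-U_t=R\eta^3\zeta e^{i\phi}\sum_ie_iZ_i+O_{\mathcal L}(b^2+b\Omega R^2+|e|),\tag{11}$$
with $Z=(-iS,\,S',\,iyS,\,-S-yS')$.

To describe the radiation we use the fact that the one-dimensional soliton is reflectionless [14]. The operators
$$D_+=S^{-1}\partial_y^2S=\partial_y^2-2\Theta\partial_y+1-2S^2,\qquad D_-=S^{-1}(\partial_y^2+2S^2)S=\partial_y^2-2\Theta\partial_y+1$$
satisfy $L_\pm D_\pm=D_\mp L_0$, as one checks on exponentials. Let $g=(1+\partial_y)^{-2}f$. Then $f\mapsto D_+\operatorname{Re}g+iD_-\operatorname{Im}g$ takes free waves in the soliton frame to solutions of the equation linearized at $S$. In the laboratory frame this map is $1+K$, where
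$$Kf=\chi(T-1)f-S^2\big(Gf+e^{2i\phi}\overline{Gf}\big),$$
$$\chi=\frac{1+\Theta}2,\qquad T=\Big(\frac{\partial_r+ik-\eta}{\partial_r+ik+\eta}\Big)^2,\qquad G=\frac{\eta^2}{(\partial_r+ik+\eta)^2}.$$
Thus, for constant $k,\eta$ and $\dot R=-2k$, $\dot\theta=k^2+\eta^2$,
$$(\partial_t-i\partial_r^2-i\mathcal V)(1+K)=(1+K)(\partial_t-i\partial_r^2),\qquad \mathcal Vw=\eta^2S^2(4w+2e^{2i\phi}\bar w).\tag{12}$$

The map $(f,\alpha)\mapsto(1+K)f+e^{i\phi}\sum\alpha_iZ_i$ is an isomorphism from $H^1\times\mathbb R^4$ to $H^1$, and from $\mathcal L\times\mathbb R^4$ to $\mathcal L$. To see this, work in the soliton frame. Given $F$, exactly one $\alpha$ makes the real part of $\tilde F=F-\sum\alpha_iZ_i$ orthogonal to $S,yS$ and its imaginary part orthogonal to $S\Theta,S(y\Theta-1)$. The functions $1,y$ span the kernel of $\partial_y^2$, and $\Theta,y\Theta-1$ span that of $\partial_y^2+2S^2$. These four conditions therefore say precisely that the solutions of $D_+\operatorname{Re}g+iD_-\operatorname{Im}g=\tilde F$ obtained by integrating from $+\infty$ and from $-\infty$ coincide. Variation of constants gives
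$$|g|+|g'|\lesssim\int\langle y-y'\rangle e^{-|y-y'|}|\tilde F(y')|\,dy' .$$
This solution is unique because homogeneous solutions grow. Finally, $f=\tilde F+4\chi g'+S^2(g+\bar g)$ is bounded in the required space.

On the half-line we use $W=1+\zeta K\zeta$ and $\zeta Z_i$. The cutoffs change the map by $O(e^{-c/b})$, so it remains an isomorphism. Moreover, $Wf=f$ for $r\le R/4$, and $W$ is the identity on functions supported there. From now on $\chi$ stands for $\zeta\chi$.

We write the solution as
$$v=U+w,\qquad w=Wz,$$
and extend $z$ as an odd function of $r$. Its $\dot H^s(\mathbb R)$ norm is a fixed multiple of the $\dot H^s(\mathbb R^3)$ norm of $z/r$. We measure it by $\|z\|_X^2=\|z\|_{\dot H^{5/8}}^2+\|z_r\|_2^2$ and by the scale-invariant quantity
$$A^2=R^{1/4}\big(\|z\|^2_{\dot H^{5/8}}+\eta^{-3/4}\|z_r\|_2^2\big).$$
The Sobolev inequality gives $|z|\lesssim A\,|r/R|^{1/8}$. We consider the maximal time interval on which this decomposition, the bounds (9) and $A\le1$ all hold.

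The operators $T^{\pm1}-1$, $G$ and their $p$-derivatives gain one derivative and have bounded, exponentially decaying kernels. Suppose $|f(R)|+\|f_r\|_2\lesssim A$, so that $|f|\lesssim A\langle y\rangle^{1/2}$. Then any term containing $S^2$, $\chi'$, $\chi^2-\chi$, or a commutator of $\chi$ with these operators is $O_{\mathcal L}(A)$. In particular,
$$\begin{gathered}w=z+\chi(T-1)z+O_{\mathcal L}(A),\qquad z=w+\chi(T^{-1}-1)w+O_{\mathcal L}(A),\\ W(\chi f)=\chi Tf+O_{\mathcal L}(A).\end{gathered}\tag{13}$$

The parameters are fixed by the condition $\alpha(p;v-U)=0$, where $\alpha(p;F)$ is the $\mathbb R^4$ component of the inverse map. The $p$-derivative of this condition is $-\alpha(p;\partial_pU+\partial_pW\,z)$. The functions $b\,e^{-i\phi}\partial_pU$ form, up to $O(b)$, a basis of the span of the $Z_i$. By (13), $\alpha(p;\partial_pW\,z)=O(A)$. The implicit function theorem therefore continues the decomposition. The parameters are $C^1$ in time, because $\alpha(p;F)=\alpha(p;(W-1)^2F)$ extends $\alpha$ to $H^{-1}$. At $t=0$ and small $\varepsilon$, (3) gives $\|v-U\|_{H^1}\lesssim b_0^{1/2}$ at $p=p_0$. Hence $p(0)=p_0+O(b_0^{3/2})$ and $A(0)\lesssim b_0^{3/8}\le\delta$.

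We now derive the equation for $z$. The actual motion (10) differs from the one in (12) by $O(b+|e|)$. All resulting terms are local, except the one in which $\partial_t$ falls on $T$. The commutators with $\zeta$ are exponentially small, and they lie in $\mathcal L$ because $K$ gains a derivative. Using (13) we obtain
$$(\partial_t-i\partial_r^2-i\mathcal V)Wz=W(z_t-iz_{rr}+\chi Jz)+O_{\mathcal L}\big((b+|e|)A\big),$$
where $J=T^{-1}\dot T$ has the purely imaginary symbol
$$J(\xi)=4i\,\frac{\dot\eta(\xi+k)-\eta\dot k}{(\xi+k)^2+\eta^2},\qquad J_0:=J(0)=4i\frac{d}{dt}\arctan\sqrt Y .\tag{14}$$

The shell $U$ has size $1/b$ and sits at $r\sim1/b$, while $\varepsilon\lesssim b$. Expanding the polynomial $\mathcal N$ thus gives
$$\mathcal N(U+w)-\mathcal N(U)=\mathcal Vw+\mathcal N(w)+O_{\mathcal L}(bA).$$
Let $\zeta_0(r)=\zeta(2r)$. Then $\|\mathcal N(\zeta_0w)\|_{H^1}\lesssim b^{3/2}A$. The rest of $\mathcal N(w)$ is supported in $r\le R/4$, where $w=z$. We insert these expressions and (11) in (8) and apply the inverse map. With $\rho=A+b+\Omega R^2$, its $\mathbb R^4$ component gives $|e|/b\lesssim b\rho+|e|$. Hence $|e|\lesssim b^2$, and for $r>0$
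$$z_t-iz_{rr}=-\chi Jz+\kappa z+F_1+F_2+F_3,\tag{15}$$
$$\|F_1\|_{\mathcal L}\lesssim b\rho,\qquad\|F_2\|_{H^1}\lesssim b^{3/2}A,\qquad F_3=i\mathcal N(z)-i\mathcal N(\zeta_0z).$$

The motion of the shell follows from (10). In the variable $s=\ln(R(0)/R)$, and up to errors $O(b)$,
$$\frac{d\ln Y}{ds}=4-\tfrac43Y-2\Gamma,\quad \frac{d\ln\Gamma}{ds}=7-\tfrac23Y-4\Gamma,\quad\frac{d\ln b}{ds}=\Gamma-1,\quad\frac{d\ln\mu}{ds}=-\Gamma.\tag{16}$$
The first two equations form a Lotka-Volterra system. Its flow points inward on the lines $Y=1/4$, $Y=4$ and $\Gamma=7/4$ that bound (9).

Initially $\Gamma$ is small. It grows at a rate of at least $1/4$ until it reaches $1$, and it stays above $1$ afterwards. In this first stage $\int\Gamma\,ds\le4$. Therefore $b\lesssim b_0e^{-s/2}$, $\mu\asymp\mu_0$ and $\Gamma\asymp\varepsilon\mu_0^3/R^5$. The stage ends at $R\asymp R_b:=(\varepsilon\mu_0^3)^{1/5}$. During it, $\frac{d}{ds}|Y-3|\le-\frac13|Y-3|+O(\Gamma+b)$.

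In the second stage put $\tilde Y=Y-\frac12$, $\tilde\Gamma=\Gamma-\frac53$ and
$$\Phi=\tilde Y-\tfrac12\ln2Y+3\tilde\Gamma-5\ln(3\Gamma/5).$$
This function is comparable to $\tilde Y^2+\tilde\Gamma^2$, and
$$d\Phi/ds=-\tfrac43\tilde Y^2-4\tilde Y\tilde\Gamma-12\tilde\Gamma^2+O(b\,\Phi^{1/2}).$$
The quadratic form is negative definite. After a bounded interval of $s$, the point $(Y,\Gamma)$ therefore stays near $(\frac12,\frac53)$, and $b$ grows exponentially.

Let $\nu$ be $b$ plus the distance from $(Y,\Gamma)$ to the nearer of $(3,0)$ and $(\frac12,\frac53)$. The inequalities of the two stages give
$$\Big|\frac{dY}{ds}\Big|+\Big|\frac{d\nu}{ds}\Big|\lesssim\nu,\qquad\int\nu\,ds\lesssim1,\qquad\int b^{1/8}ds\lesssim\delta.\tag{17}$$
By (14), $|J_0|\lesssim b\nu$.

We next show that the radiation stays small. Divide the $s$ axis into blocks of a small fixed length $\ell$, chosen before $\delta$. In block $j$, which starts at $t_j$, take units with $\eta(t_j)=1$. Then $\eta\ge1$, the block lasts a time $O(\ell/b)$, and $b$ and $\nu$ vary by bounded factors. With $\Lambda$ running over $|\partial_r|^{5/8}$ and $\partial_r$, define on the block
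$$\|z\|_{\mathcal S}=\sup_t\|z\|_X+\sum_\Lambda\|\Lambda z\|_{L^4_tL^\infty_r}+\|z/r\|_{L_t^{16/7}L_r^\infty}+\|z/r\|_{L^4_tL_r^\infty}.$$

The Strichartz estimates in one and three dimensions [15], together with the Gagliardo-Nirenberg inequality, give $\|e^{it\partial_r^2}z\|_{\mathcal S}\lesssim\|z\|_X$ for odd $z$. The Christ-Kiselev lemma [16] states that an $L^p_t\to L^q_t$ bound for an integral operator passes to its retarded part if $p<q$. Consequently the Duhamel response to a source $F$, extended as $F(r)-F(-r)$, is bounded in $\mathcal S$ by $\|F\|_{L^1_tX}$. It is also bounded by $\|F\|_{L^{4/3}_t\mathcal L}$, because $\|\Lambda F\|_1\lesssim\|F\|_{\mathcal L}$.

We also need the response to a moving step $c(t)\chi$. It satisfies
$$\|\text{response}\|_{\mathcal S}\lesssim b^{-3/8}\|c\|_{L^2_t}.\tag{18}$$
To prove this, fix a step $\chi_0$ whose derivative has a smooth Fourier transform $\beta(\xi)$ supported in $|\xi|\le1/4$. The difference $\chi-\chi_0(r-R)$ is bounded in $\mathcal L$ and contributes $O(b^{-1/4}\|c\|_2)$. The squared $X$ norm of $\int e^{-it\partial_r^2}c(t)\chi_0(r-R(t))\,dt$ is a quadratic form in $c$ with kernel proportional to
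$$\int(|\xi|^{-3/4}+1)|\beta(\xi)|^2e^{i(t-t')(\xi^2+V\xi)}d\xi .$$
Here $V\ge0.9$ is the mean speed of the shell between $t'$ and $t$, so the phase is not stationary. One integration by parts in $|\xi|>|t-t'|^{-1}$ bounds the kernel by $C|t-t'|^{-1/4}$. Schur's test bounds the form by $Cb^{-3/4}\|c\|_2^2$, and the Christ-Kiselev lemma gives (18).

Now write $J=J_0+J_1$ and
$$\chi Jz=\chi J_1z+J_0\chi\,(z-z(R))+J_0z(R)\chi .$$
The function $J_1z$ is the convolution of $z_r$ with a kernel $O(be^{-|r|})$, and $\|\chi J_1z\|_{H^1}\lesssim b\|z\|_X$. Hardy's inequality
$$\int|z-z(R)|^2|r-R|^{-5/4}dr\lesssim\|z\|^2_{\dot H^{5/8}}$$
and the difference formula for the $\dot H^{5/8}$ norm give $\|\chi(z-z(R))\|_X\lesssim\|z\|_X$. The last term is covered by (18), since $|z(R)|\lesssim b^{-1/8}\|z\|_X$. The difference formula in $\mathbb R^3$ also gives
$$\|F_3\|_{L^1_tX}\lesssim\big(\|z/r\|^2_{L^2_tL^\infty_r}+\|z/r\|^4_{L^4_tL^\infty_r}\big)\|z\|_{\mathcal S}\lesssim b^{-1/8}\|z\|_{\mathcal S}^3+\|z\|_{\mathcal S}^5 .$$
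This is $O(b^{1/8}\|z\|_{\mathcal S})$ as long as $\|z\|_{\mathcal S}\lesssim b^{1/8}$.

Split $z=z_1+z_2$, where $z_1$ has initial value $z(t_j)$ and source $-\chi J_1z$. The bounds above yield
$$\|z_1\|_{\mathcal S}\lesssim\|z(t_j)\|_X+\ell\|z\|_{\mathcal S},\qquad\|z_2\|_{\mathcal S}\lesssim(\ell^{1/2}\nu+b^{1/8})\|z\|_{\mathcal S}+b^{1/4}(b+\Omega R^2),$$
with constants independent of $\ell$. For small $\ell$, a continuity argument gives
$$\|z\|_{\mathcal S}+\|z_1\|_{\mathcal S}\lesssim\|z(t_j)\|_X+b^{1/4}(b+\Omega R^2).\tag{19}$$

The constant in (19) must not accumulate from block to block. To prevent this we use that $J_1$ is skew-adjoint:
$$\operatorname{Re}\langle\Lambda\chi J_1z_1,\Lambda z_1\rangle=\tfrac12\langle[\chi,J]\Lambda z_1,\Lambda z_1\rangle+\operatorname{Re}\langle[\Lambda,\chi]J_1z_1,\Lambda z_1\rangle .$$
From the kernels, $\|[\chi,J]f\|_2\lesssim b\|f\|_\infty$ and $|[\Lambda,\chi]f|\lesssim\langle y\rangle^{-5/8}\|f\|_\infty$. Therefore
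$$\frac d{dt}\|z_1\|_X\lesssim b\sum_\Lambda\|\Lambda z_1\|_\infty+b\|z_2\|_X .$$
The right side integrates to $O(b^{1/4}\|z_1\|_{\mathcal S}+\|z_2\|_{\mathcal S})$. Since $\eta$ increases, we find throughout the block, in any units,
$$\frac{A}{R^{1/8}}\le\big(1+C\nu_j+Cb_j^{1/8}\big)\frac{A_j}{R_j^{1/8}}+C\,\frac{b_j^{1/8}(b_j+\Omega R_j^2)}{R_j^{1/8}} .$$

By (17) the product of the prefactors is bounded, and the terms containing $\Omega$ sum to $O(\delta R_0^{-1/8})$. The terms $b_j^{9/8}R_j^{-1/8}$ sum to $O(b_0R_0^{-1/8})$ until the exponential growth of $b$ sets in. After that they increase geometrically. Thus
$$A\lesssim\delta\,(R/R_0)^{1/8}+b^{9/8}.\tag{20}$$
For small $\delta$ this improves the assumption $A\le1$. Our description therefore holds until $b$ reaches $\delta^8$. This moment defines $t_c$.

The loss laws now follow. In the original units, $\eta\asymp\mu_0/R^2$ in the first stage. In the second stage $\Gamma\asymp1$, so that
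$$\eta\asymp(\varepsilon R)^{-1/3}\asymp(b/\varepsilon)^{1/2}.\tag{21}$$
At $t_c$ both $R$ and $1/\eta$ are of order $\varepsilon^{1/2}$. Since $R/\eta$ decays exponentially in $s$, we have $t_c-t+\varepsilon\asymp R/\eta$. This means $\sigma\asymp(R/R_b)^3$ in the first stage and $\sigma\asymp(R/R_b)^{4/3}$ in the second. The loss rate is
$$-\dot M=2\varepsilon\lambda\int_0^\infty\frac{|v|^6}{r^4}dr=\frac{16}{15}\varepsilon\lambda\eta^4\mu\,(1+O(b)).$$
Indeed, at $\eta=1$ the shell contributes a term of order $b^{-2}$ to the integral, the cross terms $O(b^{-1})$, and $w$ alone $O(\|w_r\|_2^6)=O(1)$. Substituting the two laws for $\eta$ gives (4).

Comparison with (16) shows that $\frac d{ds}(M-\mu/\lambda)=O(b\mu)=O(R)$. Since $M(0)=\mu(0)+O(R_0)$ and $\mu(t_c)\to0$, we get $M(t_c)\lesssim R_0=b_0\mu_0/2$. As $M$ decreases, this proves (5).

We turn to the explosion. The first task is to separate the atoms near the center from the radiation that was present earlier. Let $t_1$ be the first time at which the two terms in (20) are equal. It lies in the period of growing $b$, and $b(t_1)\to0$ as $\varepsilon\to0$. For $t\ge t_1$ we have $A\lesssim b^{9/8}$ and $\Omega R^2\le b$. Put
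$$z_*(t)=\exp\Big(\int_{t_1}^t(\kappa-J_0)\,dt'\Big)\,e^{i(t-t_1)\partial_r^2}z(t_1).$$
By (20) and (21),
$$\|z_*\|_{\dot H^{5/8}}\lesssim\delta R_0^{-1/8},\qquad\|\partial_rz_*\|_2=o(\varepsilon^{-1/4}).\tag{22}$$

According to (15), the difference $z-z_*$ is driven by
$$J_0(1-\chi)z-\chi J_1z+F_1+F_2+F_3 .$$
On one block, with $\eta(t_j)=1$, the $L^1_tL^2_r$ norm of the first term is $O(R^{1/2}A)=O(b^{5/8})$. The next three terms give $O(b)$. The term $F_3$ is supported in $r\le R/4$, so Hardy's inequality and (19) bound it by $CR^{5/8}b^{1/8}\|z\|_{\mathcal S}\lesssim b^{3/4}$. In the original units a block thus contributes $O(\eta^{-1/2}b^{5/8})$, which is at most $C_\delta\varepsilon^{1/4}b^{3/8}$. Summing the geometric series gives $\|(z-z_*)(t_c)\|_2\le C_\delta\varepsilon^{1/4}$.

Now choose units with $\varepsilon=1$, so that $R,\eta,k\asymp1$ at $t_c$. Limits still refer to the original $\varepsilon\to0$. Let $f$ solve (7) with $f(t_c)=\lambda^{-1/2}T(0)z_*(t_c)/r$, where the unimodular number $T(0)$ is the symbol of $T$ at $\xi=0$. Put $h=\tilde u-f$. From (13),
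$$\|Wz_*-T(0)z_*\|_2\le C_\delta\|\partial_rz_*\|_2 .$$
Also $|v(R)|\ge1/(2b)$, while $|v(R)|\lesssim R^{1/4}\|\tilde u\|_{\dot H^{3/4}}$. Hence, at $t_c$,
$$\|h\|_2+\|\nabla\tilde u\|_2\le C_\delta,\qquad\|\tilde u\|_{\dot H^{3/4}}\ge1/C_\delta .\tag{23}$$

The remaining time interval is shorter than $2R_0^2$, so on it $\|f\|_{L^2_tL^\infty_x}\lesssim R_0^{1/8}\|f\|_{L_t^{16/7}L^\infty_x}$. Equation (22), the Strichartz estimates and the nonlinear bound used for $F_3$ then give
$$\|f\|_{L^2_tL^\infty_x}\lesssim\delta,\qquad\|f\|_{L^{10}_{t,x}}+\sup_t\|f\|_{\dot H^{5/8}\cap\dot H^1}\to0 .\tag{24}$$
In particular, $f$ is bounded in $L^\infty_tL^4_x$ and in $L^6_{t,x}$.

We need bounds on $h$ that are uniform over this long interval. Let $B=\sup_t\|h\|_2^2+\iint|h|^6$. The inequality $\operatorname{Re}[(|\tilde u|^4\tilde u-|f|^4f)\bar h]\gtrsim|h|^6$ and Eq. (7) give
$$B\lesssim\|h(t_c)\|_2^2+\iint\big(|f|^2|h|^2+|f||h|^3\big)\lesssim C_\delta^2+\delta^2B+\|f\|_{L^{10}_{t,x}}\|h\|^3_{L^{10/3}_{t,x}}.\tag{25}$$

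To control the last term we use the modified energy of Ref. [12]. With $n=|\tilde u|^2$ and $\mathbf j=\operatorname{Im}(\bar{\tilde u}\nabla\tilde u)$,
$$\begin{aligned}\frac d{dt}\int\Big(|\nabla\tilde u|^2-\lambda n^2+\frac{n^3}3\Big)&=\int\Big[4n\nabla n\cdot\mathbf j-2\lambda^4(n^2|\nabla\tilde u|^2+n|\nabla n|^2)-\dot\lambda n^2+\lambda^4(4\lambda n^4-2n^5)\Big]\\&\le\int(Cn^3-n^5).\end{aligned}$$
The integrated inequality is justified by the density argument of [12]. Since $\int n^2\lesssim\|f\|_4^4+\|h\|_2\|h\|_6^3$, it bounds $\sup_t\|\nabla\tilde u\|_2$ and $\|\tilde u\|_{L^{10}_{t,x}}$ in terms of $B$ and $\delta$ alone.

The time interval can therefore be divided into a bounded number of pieces on which $\|h\|_{L^{10}_{t,x}}$ is as small as we need. On each piece, in space-time norms, the Strichartz estimate reads
$$\|h\|_{10/3}\lesssim B^{1/2}+\big(\|h\|_{10/3}\|h\|_{10}+\|h\|_{10}^4+\|f\|_{10}^4\big)\|h\|_{10/3}.$$
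Hence $\|h\|_{L^{10/3}_{t,x}}$ is also bounded in terms of $B$ and $\delta$. By (24), the last term of (25) tends to zero whenever $B$ is bounded. Continuity in the upper time limit then gives, for small $\varepsilon$,
$$\sup_t\big(\|h\|_2+\|\nabla\tilde u\|_2\big)+\|h\|_{L^5_{t,x}}+\|\tilde u\|_{L^{10}_{t,x}}\le C_\delta .\tag{26}$$

These bounds imply that the fast atoms survive. For any shift $\mathbf x_0$, the difference $d=\tilde u(\cdot+\mathbf x_0)-\tilde u$ solves a linear Schrödinger equation. Its potential is bounded by a multiple of $|f|^2+|h|^2+|\tilde u|^4$ plus its translate. By (24) and (26), this is bounded in $L^1_tL^\infty_x+L^{5/2}_{t,x}$. Applying the Strichartz estimate backwards on a bounded number of subintervals gives $\|d(t_c)\|_2\le C_\delta\|d(t)\|_2$. We square this inequality and integrate it against $|\mathbf x_0|^{-9/2}d^3x_0$. With (23) and (24) we obtain
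$$\|h(t)\|_{\dot H^{3/4}}\ge1/C_\delta .\tag{27}$$

It remains to restore the trap. Any solution of (7) obeys $\frac d{dt}\|r\tilde u\|_2\le2\|\nabla\tilde u\|_2$. In the original units $\int_0^{t_c}\|\nabla\tilde u\|_2\,dt\le C_\delta\mu_0^{1/2}R_0$. So $\|r\tilde u\|_2$ is bounded uniformly in $\varepsilon$ up to $t_c$, and by (13) the same holds for $\|rz(t_1)\|_2$. Since $\Omega R_0^2\le1$, the bounds (22), (24) and (26) then give, again with $\varepsilon=1$,
$$\Omega\|rf\|_2\to0,\qquad\Omega\|rh\|_2\le C_\delta .$$

The lens transformation is unitary, and it turns $H$ into an operator whose quadratic form is comparable to $\|\nabla\cdot\|_2^2+\Omega^2\|r\cdot\|_2^2$. We keep the name $H$ for this operator. Interpolation gives $\|h\|_{\dot H^{3/4}}^2\lesssim\langle h,H^{3/4}h\rangle$. Therefore
$$\langle f,Hf\rangle\to0,\qquad\langle h,(1+H)h\rangle\le C_\delta,\qquad\langle h,H^{3/4}h\rangle\ge1/C_\delta .$$
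Energies outside $[1/C,C]$ contribute at most $C_\delta C^{-1/4}$ to the last expression. For a large constant $C$ we thus have $\|\Pi h\|_2\asymp1$, whereas $\|\Pi f\|_2\to0$. Hence $\|\Pi u\|_2\asymp1$ and $\langle u,Hu\rangle\asymp1$. In the original units this is (6), which completes the proof.

The solution shows that the loss and the burst arise at different densities. Most atoms recombine near the radius $R_b$, within the time
$$\tau_{decay}\asymp\frac{m}{\hbar}\Big(\frac{mL_3}{\hbar a^2}\Big)^{3/5}(|a|N)^{4/5}.$$
The shell density there is proportional to $L_3^{-4/5}$, and recombination is still much weaker than the mean-field attraction. The two become comparable, as in the criterion of Ref. [7], only when $N_{burst}$ atoms, up to a constant factor, are left in the shell. This last stage sets the burst energy, which is why that energy does not depend on $N$.

The result is asymptotic in $L_3$ and requires spherical symmetry and the shell states (3). One expects thin shells to be unstable to nonspherical perturbations. Our proof does not cover the quench of a cigar-shaped condensate, and it does not account for the burst fraction measured in Ref. [1].

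In conclusion, for an open set of spherically symmetric states we have derived the burst energy law $a^2/L_3$ from the GP equation with three-body losses, together with the size of the burst and the loss rate. In contrast to a weak collapse, a single collapse of this kind destroys all but a fraction $O(b_0)$ of the condensate, however small $L_3$ is.

---

[1] E. A. Donley *et al.*, Nature **412**, 295 (2001).

[2] C. Eigen *et al.*, Phys. Rev. X **6**, 041058 (2016).

[3] V. E. Zakharov and E. A. Kuznetsov, Sov. Phys. JETP **64**, 773 (1986).

[4] L. M. Degtyarev, V. E. Zakharov, and L. I. Rudakov, Sov. Phys. JETP **41**, 57 (1975); G. Fibich, N. Gavish, and X.-P. Wang, Physica D **231**, 55 (2007); J. Holmer and S. Roudenko, Appl. Math. Res. Express **2007**, abm004.

[5] F. Merle, P. Raphaël, and J. Szeftel, Duke Math. J. **163**, 369 (2014).

[6] J. Holmer, G. Perelman, and S. Roudenko, Trans. Amer. Math. Soc. **367**, 3847 (2015).

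[7] Yu. Kagan, A. E. Muryshev, and G. V. Shlyapnikov, Phys. Rev. Lett. **81**, 933 (1998).

[8] H. Saito and M. Ueda, Phys. Rev. A **63**, 043601 (2001).

[9] L. Santos and G. V. Shlyapnikov, arXiv:cond-mat/0112410.

[10] S. J. Morris *et al.*, arXiv:2411.19948.

[11] W. Ruffenach, arXiv:2607.18788.

[12] P. Antonelli and C. Sparber, Comm. Partial Differential Equations **35**, 2310 (2010); arXiv:0905.3000, Theorem 2.1 and Sec. 3.

[13] R. Carles, Math. Models Methods Appl. Sci. **12**, 1513 (2002).

[14] The functions $D_\pm e^{i\xi y}$ are the known continuum modes of the soliton. See D. J. Kaup, Phys. Rev. A **42**, 5689 (1990); S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai, SIAM J. Math. Anal. **39**, 1070 (2007).

[15] T. Cazenave, *Semilinear Schrödinger Equations* (AMS, Providence, 2003). We use $\|e^{it\nabla^2}f\|_{L^q_tL^p_x}\lesssim\|f\|_2$ for $2/q+D/p=D/2$, $q>2$, in dimensions $D=1,3$, and its dual and inhomogeneous forms.

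[16] M. Christ and A. Kiselev, J. Funct. Anal. **179**, 409 (2001).
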